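\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\topic}[1]{\par\medskip\noindent\refstepcounter{theorem}\textbf{\thetheorem\ #1}\ }

\newcommand{\X}{\mathcal{X}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\im}{im}
\newcommand{\Eqp}{\underline{\mathrm{Eq}}_*}

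\begin{document}

\title{Every homotopy type is the base of a univalent family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every space is the base of a univalent family. In particular,
every $\infty$-group is the full automorphism $\infty$-group of a space, so that
every connected space is a classifying space $B\Aut(F)$. The fiber $F$ can be
taken acyclic, and the total space aspherical. This determines the homotopy type
of Voevodsky's universe: for $\kappa$ inaccessible, the universe of
$\kappa$-small spaces is the disjoint union of $\kappa$ copies of each connected
$\kappa$-small space. For $n\geq 1$ the universe of $n$-types is built in the same
way from the $(n+1)$-types. More generally, in any $\infty$-topos every constant
object is a subobject of the object classifier, and there are $\infty$-topoi in
which no other object is. We deduce corresponding statements for $n$-topoi and
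for motivic spaces. Lastly, we construct a non-contractible space which is its own
classifying space. The main tool is a rigid form of the Kan--Thurston theorem.
\end{abstract}

\tableofcontents

\section*{Introduction}

A family $p:E\to B$ is \emph{univalent} if the paths between two points of its
base are precisely the equivalences between the fibers over them. Gepner and
Kock~\cite{GK} placed this condition of Voevodsky's in the setting of presentable
locally cartesian closed $\infty$-categories, and classified the families that
satisfy it. In an $\infty$-topos the outcome is that a univalent family is the
same thing as a subobject of an object classifier, or \emph{universe}.

Their work leaves two problems. The first is to pass from such homotopy-invariant
universes to the strict ones needed in type theory. For $\infty$-topoi this was
solved by Shulman~\cite{Shulman}, and proofs of the more general internal language
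conjecture have been announced by Maruyama~\cite{Maruyama} and
Petrowitsch~\cite{Petrowitsch}. The second concerns the classification itself,
which is only as explicit as our knowledge of the universe. What is the homotopy
type of the universe, and which objects occur inside it? This paper is about the
second problem.

For spaces, the universe is the disjoint union of the classifying spaces
$B\Aut(F)$, so we are asking an old question in homotopy theory: \emph{which spaces
classify the fibrations with some given fiber?} On fundamental groups this is the
realization problem for groups of self-equivalences, studied by Kahn~\cite{Kahn}.
Costoya and Viruel~\cite{CV} realized all finite groups by simply connected
spaces. Matumoto~\cite{Matumoto} showed that every group is an outer automorphism
group. Droste, Giraudet and G\"obel~\cite{DGG} achieved this with simple groups,
which implies that every connected $1$-type is a classifying space. In dimension
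two, Eilenberg and Mac~Lane~\cite{EM} realized classes in $H^3(Q;C)$ as
obstructions of homomorphisms $Q\to\Out(G)$, where $G$ has center $C$, but with no
control over the rest of $\Out(G)$. Higher dimensions have been studied mostly in
rational homotopy theory, where the question is attributed to Schlessinger. Lupton
and Smith~\cite{LS} obtained examples there, and also non-realization results for
simply connected rational fibers with finite-dimensional homotopy. In type theory,
Kraus and Sattler~\cite{KS} showed that the $n$th univalent universe is not an
$n$-type. As far as we know, $1$-types were the only truncation level at which
every homotopy type had been realized.

\medskip\noindent\textbf{Main results.}
We show that there is no constraint at all. Write $q^*:\Sp\to\X$ for the constant
object functor of an $\infty$-topos $\X$.

\medskip\noindent\textbf{Theorem.} (cf.~Theorem~\ref{thm:main})
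\emph{Let $\X$ be an $\infty$-topos and let $B$ be any space. There is an acyclic
map $p:E\to B$, with $E$ a $1$-type, such that $q^*p$ is a univalent family in
$\X$. In particular, every connected space is equivalent to $B\Aut(F)$ for an
acyclic space $F$.}

\medskip\noindent
As a statement about all $\infty$-topoi this is best possible: in the
$\infty$-topos of spaces over a connected space, the base of every univalent
family is constant (Proposition~\ref{prop:sharp}). The theorem also gives
univalent families with prescribed base in $n$-topoi and in motivic spaces, the
two settings in which Gepner and Kock found sporadic examples.

The fiber can be chosen in many ways, and counting them identifies the universe.

\medskip\noindent\textbf{Theorem.} (cf.~Theorem~\ref{thm:universe})
\emph{Let $\kappa$ be an inaccessible cardinal. The universe $\U_\kappa$ of
$\kappa$-small spaces is the disjoint union of $\kappa$ copies of each connected
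$\kappa$-small space. For $n\geq1$, the universe of $\kappa$-small $n$-types is the
disjoint union of $\kappa$ copies of each connected $\kappa$-small $(n+1)$-type.}

\medskip\noindent
It follows, for example, that $\U_\kappa$ is equivalent to its own square, and to
the space of $\kappa$-small $\infty$-categories. The same methods produce a
nontrivial univalent universe that contains itself.

\medskip\noindent\textbf{Theorem.} (cf.~Theorem~\ref{thm:self})
\emph{There is a non-contractible space $F$ with $B\Aut(F)\simeq F$.}

\medskip
Here is the idea of the proof. By the theorem of Kan and Thurston~\cite{KT}, a
connected space $B$ receives a map $B\Gamma\to B$ whose fiber $F$ is acyclic; it is
a space of the kind studied by Dror~\cite{Dror}. Since $\Sigma F$ is contractible, a
pointed self-map of $F$ is determined by its effect on $\pi_1$, however
complicated the higher homotopy of $F$ may be. So the pointed automorphisms of $F$
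form a discrete group. Let $P$ be the kernel of $\Gamma\to\pi_1B$. If
$\Gamma=\Aut(P)$, then that discrete group is $\Gamma$, and it follows that
$B\Gamma\to B$ is the universal fibration with fiber $F$. In
Sections~\ref{sec:sym} and~\ref{sec:rigid} we arrange that $\Gamma=\Aut(P)$, by
extending $\Gamma$ by a large acyclic wreath product. In Section~\ref{sec:sheaves}
we show that this rigidity survives in a given $\infty$-topos once the wreath
product is large enough. Section~\ref{sec:univ} contains the homotopical argument,
and Section~\ref{sec:universe} the applications to the universe.

Our fibers have uncountable fundamental groups. We do not settle the variants of
the realization problem in which the fiber is required to be simply connected or
countable.

\medskip\noindent\textbf{Terminology and notation.}
We work in ZFC and follow the conventions of [HTT]. The $\infty$-category of spaces
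is $\Sp$, and $\Sp^{\simeq}$ is its maximal subgroupoid. For a space $F$, the
$\infty$-group of self-equivalences is $\Aut(F)$, and that of pointed
self-equivalences is $\Aut_*(F)$. A space is \emph{acyclic} if its reduced integral
homology vanishes, a group is acyclic if its classifying space is, and a map is
acyclic if its fibers are. Products of groups are always unrestricted.

\section{Products of infinite symmetric groups}\label{sec:sym}

\topic{Balanced elements.}
Let $\Omega$ be an infinite set. A permutation $t$ of $\Omega$ with $t^2=1$ is
\emph{balanced} if it has $|\Omega|$ fixed points and $|\Omega|$ two-cycles.
Throughout this section
\[
G=\prod_{x\in X}\Sym(\Omega_x),
\]
where $X$ is a non-empty set and each $\Omega_x$ is infinite. If all $\Omega_x$
equal $\Omega$, we write $G=\Sym(\Omega)^X$. An element of $G$ is balanced if all
its components are. Any two balanced elements are conjugate.

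\begin{lemma}\label{lem:eight}
Every element of $G$ is a product of two elements of square $1$, and also a
product of eight balanced elements. In particular, $G$ is generated by the
conjugates of any balanced element.
\end{lemma}

\begin{proof}
The number of terms is fixed, so it suffices to treat one factor $\Sym(\Omega)$.
Each cycle of a permutation is a copy of the translation $i\mapsto i+1$ of $\ZZ/n$
or $\ZZ$, which is the composite of $i\mapsto-i$ and $i\mapsto1-i$. This gives the
first claim.

Now let $t^2=1$. Split $\Omega$ into $t$-invariant sets $\Omega'$ and $\Omega''$ of
cardinality $|\Omega|$, and write $t=t't''$ accordingly. Let $u$ be a balanced
permutation of $\Omega''$, extended by the identity. Then $u$ and $t'u$ are
balanced on $\Omega$, and $t'=(t'u)u$. The same applies to $t''$, so $t$ is a
product of four balanced elements.
\end{proof}

\begin{lemma}\label{lem:small}
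Let $\lambda$ be an infinite cardinal with $\lambda\leq|\Omega_x|$ for all $x$. Then
every homomorphism from $G$ to a group of cardinality less than $\lambda$ is
trivial.
\end{lemma}

\begin{proof}
Let $V$ be an elementary abelian $2$-group of cardinality $\lambda$. Let it act on
each $\Omega_x$ with $|\Omega_x|$ free orbits and $|\Omega_x|$ fixed points. This
embeds $V$ in $G$ so that every element other than $1$ is balanced. The
homomorphism is not injective on $V$, so its kernel contains a balanced element.
Now apply Lemma~\ref{lem:eight}.
\end{proof}

The next lemma adapts to powers the diagonal argument by which Macpherson and
Neumann~\cite{MN} bounded the cofinality of $\Sym(\Omega)$.

\begin{lemma}\label{lem:cover}
Suppose that $G=\Sym(\Omega)^X$ is the union of subgroups $H_i$, $i\in I$, where
$|I|\leq|\Omega|$. Then $G$ is generated by one of the $H_i$ together with finitely
many elements.
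\end{lemma}

\begin{proof}
For $A\subset\Omega$, regard $\Sym(A)^X$ as a subgroup of $G$. Choose pairwise
disjoint subsets $A_i\subset\Omega$ with $|A_i|=|\Omega\setminus A_i|=|\Omega|$.

We claim that for some $i$, every element of $\Sym(A_i)^X$ is the restriction to
$A_i$ of an element of $H_i$ preserving $A_i$. Otherwise, choose a counterexample
$g_i$ for each $i$. An element of $G$ that agrees with $g_i$ on $A_i$ for all $i$
then lies in no $H_i$, a contradiction.

Fix such an $i$, and let $t$ be a balanced element of the group $\Sym(A_i)^X$. Its
conjugates in that group are all $H_i$-conjugates of $t$. So
$\langle H_i,t\rangle$ contains $\Sym(A_i)^X$, by Lemma~\ref{lem:eight}.

Finally, split $\Omega$ into three sets $C_1,C_2,C_3$ of cardinality $|\Omega|$.
Each two-cycle misses one of them. Hence every element of $G$ of square $1$ is a
product of elements of the three groups $\Sym(\Omega\setminus C_j)^X$. These groups
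therefore generate $G$, and each of them is conjugate to $\Sym(A_i)^X$. So $G$ is
generated by $H_i$, $t$ and three conjugating elements.
\end{proof}

For a single factor, the following result is due to de la Harpe and
McDuff~\cite{HM}. We need it for infinite products. As in their proof, we combine
an action on an acyclic complex with the repetition argument of
Mather~\cite{Mather}.

\begin{proposition}\label{prop:acyclic}
The group $G$ is acyclic.
\end{proposition}

\begin{proof}
Let $D=\coprod_x\Omega_x$, regarded as a set over $X$. Call $A\subset D$
\emph{large} if $|A\cap\Omega_x|=|\Omega_x|$ for all $x$. In that case the subgroup
$G(A)$ of elements supported in $A$ is isomorphic to $G$.

Let $L$ be the following simplicial complex. Its vertices are the injections
$f:D\to D$ over $X$ whose image has large complement. A finite set of vertices is a
simplex if their images are pairwise disjoint and the union of the images has
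large complement. The link of any vertex is isomorphic to $L$.

Step 1: \emph{$L$ is acyclic.} It is non-empty. Let $n\geq0$, assume that
$\tilde H_{n-1}(L)=0$, and let $z$ be a reduced $n$-cycle, with vertices
$f_1,\dots,f_m$. Finitely many sets of the same infinite cardinality have pairwise
disjoint subsets of that cardinality, and these subsets can be halved. Doing this
over each $x$, we find vertices $g_1,\dots,g_m$ which span a simplex and satisfy
$\im g_i\subset\im f_i$.

Write $z=f_1*c+r$, where $c$ is a chain in the link of $f_1$ and $r$ does not
involve $f_1$. Then $c$ is a reduced $(n-1)$-cycle, so $c=\partial d$ for a chain
$d$ in the link of $f_1$. This link is contained in the link of $g_1$, and
\[
\partial(f_1*d-g_1*d)=g_1*c-f_1*c .
\]
So $z$ is homologous to $g_1*c+r$. Replacing $f_2,\dots,f_m$ in the same way, we
reach a cycle supported on a single simplex. Hence $z$ is a boundary.

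Step 2: \emph{the spectral sequence.} Let $W_k$ be the set of ordered
$(k+1)$-tuples of vertices, repetitions allowed, that span a simplex of $L$. The
simplicial set $W$ has the homology of $L$, and $G$ acts on it by postcomposition.
The stabilizer of a tuple is $G(A)$, where $A$ is the complement of the union of
the images. Two tuples lie in the same orbit exactly when they have the same
pattern of repetitions. So $W_k/G$ is the set of equivalence relations on
$\{0,\dots,k\}$. Adjoining a singleton class in the first position is a chain
contraction, so $W/G$ is acyclic. By Step 1 there is a spectral
sequence\footnote{\cite[Sections VII.5 and VII.7]{Brown}}
\[
E^1_{k,l}=\bigoplus_{\sigma\in W_k/G}H_l(G_\sigma)\ \Longrightarrow\ H_{k+l}(G),
\]
and we have just seen that $E^2_{k,0}=0$ for $k>0$.

Let $n\geq1$, and assume inductively that $H_l(G)=0$ for $0<l<n$. Then the rows
$0<l<n$ vanish. So the inclusion $\iota:G(A)\to G$ of the stabilizer of a vertex is
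surjective on $H_n$. Here both $A$ and its complement are large.

Step 3: \emph{$\iota$ is zero on $H_n$.} Put $A_0=A$, and split its complement into
large sets $A_{-1},A_1,A_2,\dots$. Identify each $A_j$ with $A$ over $X$. For
$j=0,1$, let $\sigma_j:G(A)\to G$ be the diagonal action on $A_j,A_{j+1},\dots$,
extended by the identity. The homomorphisms $\sigma_0$ and $\sigma_1$ are
conjugate, by an element that shifts $A_j$ to $A_{j+1}$ for $j\geq0$ and maps
$A_{-1}$ onto $A_{-1}\cup A_0$. Moreover $\sigma_0$ is the product of $\iota$ and
$\sigma_1$, whose images commute. By the inductive hypothesis and the K\"unneth
formula,
\[
H_n(G(A)\times G(A))=H_n(G(A))\oplus H_n(G(A)).
\]
So on $H_n$ we have $\sigma_{1*}=\sigma_{0*}=\iota_*+\sigma_{1*}$. Thus $\iota_*=0$,
and $H_n(G)=0$ by Step 2.
\end{proof}

\topic{Automorphisms.}\label{top:aut}
We use two classical facts about an infinite set
$\Omega$.\footnote{\cite[Sections 8.1 and 8.2]{DM}} The group of even finitary
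permutations is simple and has trivial centralizer in $\Sym(\Omega)$. Every
automorphism of $\Sym(\Omega)$ is inner (Schreier--Ulam).

We also use the following observation. If an automorphism $\alpha$ of a group
fixes a normal subgroup pointwise, then each $g^{-1}\alpha(g)$ centralizes that
subgroup. So if the centralizer is trivial, $\alpha$ is the identity.

A centerless group $M$ will be identified with its group of inner automorphisms.
Its centralizer in $\Aut(M)$ is trivial.

\begin{lemma}\label{lem:autpower}
The automorphism group of $\Sym(\Omega)^X$ is $\Sym(\Omega)^X\rtimes\Sym(X)$.
\end{lemma}

\begin{proof}
The semidirect product clearly acts faithfully. Let $S_x$ be the factor at $x$, and
let $A_x\subset S_x$ be its group of even finitary permutations. If a normal
subgroup contains an element $m$ with $m_x\neq1$, then it contains $[m,A_x]\neq1$,
and hence all of $A_x$. So the $A_x$ are exactly the minimal normal subgroups. Since
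$S_x$ is the double centralizer of $A_x$, every automorphism permutes the $S_x$.
After composing with an element of $\Sym(X)$ and an inner automorphism, it is the
identity on each $S_x$. The $S_x$ generate a normal subgroup with trivial
centralizer, so the automorphism is now the identity.
\end{proof}

\section{Rigid Kan--Thurston resolutions}\label{sec:rigid}

\begin{lemma}\label{lem:normalizer}
Let $M$ be a centerless group, and let $M\subset H\subset\Aut(M)$ be a subgroup such
that every homomorphism $M\to H/M$ is trivial. Then $H$ is centerless, and
conjugation identifies $\Aut(H)$ with the normalizer of $H$ in $\Aut(M)$.
\end{lemma}

\begin{proof}
Since $M$ has trivial centralizer in $\Aut(M)$, the group $H$ is centerless and its
normalizer acts faithfully on it. Let $\alpha\in\Aut(H)$. By hypothesis $\alpha$ and
$\alpha^{-1}$ map $M$ into $M$, so $\alpha$ restricts to some $a\in\Aut(M)$. For
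$h\in H$ and $m\in M$ we have
$\alpha(h)\,a(m)\,\alpha(h)^{-1}=a(hmh^{-1})$. This says that $\alpha(h)=aha^{-1}$ in
$\Aut(M)$.
\end{proof}

\topic{A permutation group attached to a graph.}\label{top:graph}
Let $\Lambda$ be a group. By a theorem of de Groot~\cite{deGroot} and
Sabidussi~\cite{Sabidussi}, $\Lambda$ is the automorphism group of a non-empty simple
graph. Let $X$ be its set of vertices. Let $C$ be the set of its vertices and
edges, regarded as subsets of $X$ with one or two elements. For a set $\Omega$ of
infinite cardinality $\lambda$, put
\[
K=\Sym(\Omega)^X,\qquad \widehat K=K\rtimes\Lambda,\qquad
Y=\coprod_{c\in C}\Omega^{c}.
\]
The group $\widehat K$ acts faithfully on $Y$: for $y:c\to\Omega$ we set
$(ky)(x)=k_x(y(x))$ when $k\in K$, and $\tau y=y\circ\tau^{-1}$ when
$\tau\in\Lambda$. The orbits of $K$ are the sets $\Omega^c$.

\begin{lemma}\label{lem:weyl}
The normalizer of $K$ in $\Sym(Y)$ is $\widehat K$.
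\end{lemma}

\begin{proof}
Let $s\in\Sym(Y)$ normalize $K$. By Lemma~\ref{lem:autpower}, conjugation by $s$
agrees on $K$ with conjugation by some $(k,\tau)\in K\rtimes\Sym(X)$. In particular
it carries the factor $S_x$ to $S_{\tau x}$. Now $S_x$ acts nontrivially on
$\Omega^c$ if and only if $x\in c$. Since $s$ permutes the orbits of $K$, it must
carry $\Omega^c$ to $\Omega^{\tau c}$. Hence $\tau C=C$, which means that
$\tau\in\Lambda$.

Replacing $s$ by $(k,\tau)^{-1}s$, we may assume that $s$ centralizes $K$ and
preserves each orbit. For $y\in\Omega^c$, the point $s(y)$ is then fixed by the
stabilizer of $y$. The only such point of $\Omega^c$ is $y$, so $s=1$.
\end{proof}

\begin{theorem}\label{thm:N}
Let $\Lambda$ be a group and $\lambda$ an infinite cardinal. For every sufficiently
large cardinal $\mu>\lambda$ there is a group $N$ with the following properties.
\begin{enumerate}
\item $N$ is acyclic and centerless, and $\Out(N)\cong\Lambda$.
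\item $N=M\rtimes K$, where $M$ is a power of $\Sym(\mu)$ and $K$ is a power of
$\Sym(\lambda)$.
\item $M$ has cardinality $2^\mu$. It is normal in $\Aut(N)$, with trivial centralizer
and index less than $\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $K\subset\widehat K\subset\Sym(Y)$ as in~\ref{top:graph}, and let
$\mu>|\widehat K|$. Note that $|Y|\leq|K|$. Put $M=\Sym(\mu)^Y$, a group of
cardinality $2^\mu$, and
\[
N=M\rtimes K\ \subset\ M\rtimes\Sym(Y)=\Aut(M).
\]
Both $M$ and $K$ are acyclic by Proposition~\ref{prop:acyclic}, so $N$ is acyclic by
the Hochschild--Serre spectral sequence. Every homomorphism $M\to K$ is trivial by
Lemma~\ref{lem:small}. So Lemma~\ref{lem:normalizer} shows that $N$ is centerless and
that $\Aut(N)$ is the normalizer of $N$ in $\Aut(M)$. By Lemma~\ref{lem:weyl}, this
normalizer is $M\rtimes\widehat K$. This gives (3), and also
$\Out(N)=\widehat K/K=\Lambda$.
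\end{proof}

\begin{definition}\label{def:rigid}
Let $B$ be a pointed connected space and $\mu$ an infinite cardinal. A \emph{rigid
resolution of $B$ of size $\mu$} is a pointed acyclic map $p:B\Gamma\to B$, with
$\Gamma$ a discrete group, such that the kernel $P$ of $\Gamma\to\pi_1B$ satisfies
the following conditions.
\begin{enumerate}
\item[(R1)] The conjugation map $\Gamma\to\Aut(P)$ is bijective.
\item[(R2)] $P$ contains a subgroup $M$ of cardinality $2^\mu$ which is a power of
$\Sym(\mu)$, and which is normal in $\Gamma$ with trivial centralizer and index less
than $\mu$.
\end{enumerate}
In particular $P$ is centerless, and $|P|=|\Gamma|=2^\mu$.
\end{definition}

\begin{theorem}\label{thm:resolution}
Every pointed connected space has rigid resolutions of all sufficiently large
sizes.
\end{theorem}

\begin{proof}
The Kan--Thurston theorem~\cite{KT} provides a group $\Gamma_0$ and a pointed acyclic
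map $B\Gamma_0\to B$. Let $P_0$ be the kernel of $\Gamma_0\to\pi_1B$. Apply
Theorem~\ref{thm:N} with $\Lambda=\Gamma_0$ and $\lambda>|\Gamma_0|$, and put
$\Gamma=\Aut(N)$. We obtain an extension
\[
1\longrightarrow N\longrightarrow\Gamma\longrightarrow\Gamma_0\longrightarrow1 .
\]
The map $B\Gamma\to B\Gamma_0$ has acyclic fiber $BN$. Acyclic maps are closed under
composition, by the Serre spectral sequence, so $B\Gamma\to B$ is acyclic.

The kernel $P$ is the preimage of $P_0$. Thus $N\subset P\subset\Aut(N)$, and
$|P/N|<\lambda$. By Lemma~\ref{lem:small}, applied first to $M$ and then to $K$, every
homomorphism $N\to P/N$ is trivial. By Lemma~\ref{lem:normalizer}, $\Aut(P)$ is the
normalizer of $P$ in $\Gamma$, which is all of $\Gamma$. This is (R1). Condition (R2)
is part of Theorem~\ref{thm:N}.
\end{proof}

\begin{remark}\label{rem:size}
Let $\kappa$ be inaccessible, and suppose that $B$ is $\kappa$-small. Then $\Gamma_0$
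and the graph of~\ref{top:graph} can be chosen of cardinality less than $\kappa$:
apply the two cited theorems inside $V_\kappa$, which is a model of ZFC containing
all subsets of its elements. So $B$ has rigid resolutions of all sufficiently large
sizes $\mu<\kappa$.
\end{remark}

\section{Constant sheaves of groups}\label{sec:sheaves}

This section is needed only for $\infty$-topoi other than $\Sp$.

\topic{Sections and partitions.}
Let $T$ be an object of an $\infty$-topos $\X$. For a space $A$, write
$A_T=T\times q^*A$ for the constant object of $\X_{/T}$. For a set $H$, write $H(T)$
for the set of sections of $H_T$. Coproducts in $\X$ are disjoint and universal, so
such a section amounts to a decomposition $T\simeq\coprod_{h\in H}T_h$. Its
\emph{values} are those $h$ for which $T_h$ is not initial. The \emph{constant}
sections form the image of the map $H\to H(T)$, which is injective unless $T$ is
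initial.

A \emph{partition} of $T$ is a set of non-initial subobjects whose coproduct is $T$.
The partitions of $T$ form a set, and any two have a common refinement.

If $G$ and $H$ are groups, then a homomorphism of sheaves $G_T\to H_T$ is the same as
a homomorphism $G\to H(T)$. We call it \emph{locally constant} if there is a
partition of $T$ over each member of which it is induced by a homomorphism
$G\to H$.

\begin{example}
Maps of constant sheaves need not be locally constant, and so $q^*$ does not
preserve univalence in general. On the one-point compactification of $\NN$,
consider the automorphism of the constant sheaf with stalk $\NN$ which is the
transposition $(n\ \ n{+}1)$ at the point $n$ and the identity at $\infty$. It does
not come from a section of $q^*\Sym(\NN)$.
\end{example}

\begin{lemma}\label{lem:locconst}
Let $M$ be a power of $\Sym(\mu)$, with $\mu$ infinite, and suppose that $T$ has at
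most $\mu$ partitions. Then for every group $H$, every homomorphism
$\alpha:M_T\to H_T$ is locally constant.
\end{lemma}

\begin{proof}
For a partition $\mathfrak p$, let $M_{\mathfrak p}$ be the subgroup of those $m\in M$
for which $\alpha(m)$ is constant on each member of $\mathfrak p$. These subgroups
cover $M$. By Lemma~\ref{lem:cover}, $M$ is generated by one of them together with
finitely many elements, hence by finitely many of them. If $\mathfrak q$ is a common
refinement of the corresponding partitions, then $M_{\mathfrak q}=M$.
\end{proof}

\begin{proposition}\label{prop:sheafrigid}
Let $(\Gamma,P,M)$ be the groups of a rigid resolution of size $\mu$, and suppose that
$T$ has at most $\mu$ partitions.
\begin{enumerate}
\item The conjugation map $\Gamma(T)\to\Aut(P_T)$ is bijective.
\item If $H$ is a group with $|H|<\mu$ and $P_T\cong H_T$, then $T$ is initial.
\end{enumerate}
\end{proposition}

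\begin{proof}
(1) If a section of $\Gamma_T$ acts trivially, then each of its values centralizes $P$
and so equals $1$. This proves injectivity.

Let $\alpha$ be an automorphism of $P_T$. By Lemma~\ref{lem:locconst}, there is a
partition over whose members the restrictions of $\alpha$ and $\alpha^{-1}$ to $M_T$
are induced by homomorphisms of groups. Fix a member $T'$, with homomorphisms
$\beta,\beta':M\to P$. Since $|P/M|<\mu$, both take values in $M$ by
Lemma~\ref{lem:small}. They are therefore mutually inverse automorphisms of $M$.

Let $g\in P$, and let $h$ be a value of $\alpha(g)$ over $T'$. Then
\[
h\,\beta(m)\,h^{-1}=\beta(gmg^{-1})\qquad\text{for all }m\in M .
\]
Since $\beta(M)=M$ has trivial centralizer, at most one $h$ satisfies this condition.
So $\alpha(g)$ is constant over $T'$. The same applies to $\alpha^{-1}$. Hence over $T'$
the map $\alpha$ is induced by an automorphism of $P$, which by (R1) is conjugation by
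an element of $\Gamma$. As $T'$ varies, these elements define a section of $\Gamma_T$
inducing $\alpha$.

(2) The monomorphism $M_T\to P_T\cong H_T$ is locally constant by
Lemma~\ref{lem:locconst}, and so it is trivial by Lemma~\ref{lem:small}. Since
$M\neq1$, this forces $T$ to be initial.
\end{proof}

\section{Univalent families with constant base}\label{sec:univ}

\topic{Pointed transport.}
Let $p:E\to B$ be a map in an $\infty$-topos $\X$. The projection $E\times_BE\to E$,
with its diagonal section, is a family of pointed objects. Its fiber over a global
point $e:1\to E$ is the fiber $F_e$ of $p$ through $e$, pointed by $e$. For two global
points $e$ and $e'$, transport in this family is a map
\[
\mathrm{tr}_{e,e'}:1\times_E1\longrightarrow\Eqp(F_e,F_{e'})
\]
from the object of paths between them to the object of pointed equivalences. The
latter exists by \cite[Theorem 2.10]{GK}, and its sections over $T$ are the pointed
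equivalences $T\times F_e\to T\times F_{e'}$ in $\X_{/T}$.

\begin{lemma}\label{lem:criterion}
Let $p:E\to B$ be an effective epimorphism, and let $e_i:1\to E$, $i\in I$, be points
such that $\coprod_I1\to E$ is an effective epimorphism. If all the maps
$\mathrm{tr}_{e_i,e_j}$ are equivalences, then $p$ is univalent.
\end{lemma}

\begin{proof}
Write $p$ as the pullback, along some $\chi:B\to U$, of the universal family
$U_*\to U$ of a sufficiently large object classifier.\footnote{[HTT 6.1.6.8]} By
\cite[Corollary 3.10]{GK}, we must show that $\chi$ is a monomorphism.

Let $\chi':E\to U_*$ be the pullback of $\chi$. By \cite[Proposition 6.4]{GK}, paths in
$U_*$ are the same as pointed equivalences between the corresponding pointed objects.
So $\mathrm{tr}_{e_i,e_j}$ is the pullback along $(e_i,e_j):1\to E\times E$ of the
diagonal $E\to E\times_{U_*}E$. These points cover $E\times E$, so the diagonal of
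$\chi'$ is an equivalence.

The diagonal of $\chi'$ is in turn the pullback of the diagonal $B\to B\times_UB$
along $E\times_{U_*}E\to B\times_UB$. This last map is a pullback of $p$, hence an
effective epimorphism. So the diagonal of $\chi$ is an equivalence as well.
\end{proof}

The following lemma is the homotopical core of the argument.

\begin{lemma}\label{lem:discrete}
Let $p:B\Gamma\to B$ be a pointed acyclic map with fiber $F$, and assume that the
kernel $P$ of $\Gamma\to\pi_1B$ is centerless. Let $T$ be an object of $\X$.
\begin{enumerate}
\item $P_T$ is the quotient of the sheaf of groups $\pi_1(F_T)$ by its center.
\item The space $\Aut_*(F_T)$ is discrete, and the map
$\rho:\Aut_*(F_T)\to\Aut(P_T)$ given by (1) is injective.
\item The composite of $\rho$ with the transport map $\Gamma(T)\to\Aut_*(F_T)$ of $q^*p$
is the conjugation map.
\end{enumerate}
\end{lemma}

\begin{proof}
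(1) The homomorphism $\pi_1F\to\Gamma$ has image $P$. Its kernel is the image of
$\pi_2B$, which is central in $\pi_1F$. Since $P$ is centerless, the kernel is exactly
the center of $\pi_1F$. Inverse image functors preserve homotopy
sheaves,\footnote{[HTT 6.5.1.4]} so $\pi_1(F_T)=(\pi_1F)_T$. Finally, a section of a
constant sheaf of groups is central if and only if all its values are.

(2) Put $RA=\Map_\X(T,q^*A)$. The functor $R:\Sp\to\Sp$ preserves finite limits, and
$\Map_*(F_T,A_T)\simeq\Map_*(F,RA)$ for every pointed space $A$. We therefore have a
fiber sequence
\[
\Map_*(F,RF)\longrightarrow\Map_*(F,R(B\Gamma))\longrightarrow\Map_*(F,RB).
\]
As $F$ is acyclic, $\Sigma F$ is simply connected with trivial homology, and hence
contractible. So the loop space $\Map_*(\Sigma F,RB)$ of the third term is
contractible. It follows that the first map is the inclusion of a union of
components.

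Now $R(B\Gamma)$ is a $1$-type with fundamental group $\Gamma(T)$, and $F$ is connected.
So the middle term is the set
\[
\Hom(\pi_1F,\Gamma(T))=\Hom(\pi_1(F_T),\Gamma_T).
\]
Thus the pointed self-maps of $F_T$ form a discrete space, and such a map $h$ is
determined by the composite of $\pi_1(h)$ with $\pi_1(F_T)\to\Gamma_T$. If $h$ is an
equivalence, this composite is
\[
\pi_1(F_T)\longrightarrow P_T\xrightarrow{\ \rho(h)\ }P_T\subset\Gamma_T .
\]
So $h$ is determined by $\rho(h)$.

(3) Both maps come from maps of sheaves out of $\Gamma_T$, so it suffices to compare
them on constant sections. Since $q^*$ is left exact, this reduces us to the case of
spaces. There we have a map of pointed families
$B\Gamma\times_BB\Gamma\to B\Gamma\times B\Gamma$ over $B\Gamma$, which on fibers is
$F\to B\Gamma$. The monodromy of the second family acts on $\pi_1(B\Gamma)=\Gamma$ by
conjugation. So the monodromy of the first acts by conjugation on the image $P$ of
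$\pi_1F$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\X$ be an $\infty$-topos and let $B$ be a space. There is an acyclic map
$p:E\to B$, with $E$ a $1$-type, such that $q^*p$ is a univalent family in $\X$. If
$\X=\Sp$ and $B$ is connected, then $p$ may be taken to be any rigid resolution of
$B$.
\end{theorem}

\begin{proof}
Choose a set of objects $T$ that generates $\X$ under colimits, and a cardinal $\nu$
such that each of them has at most $\nu$ partitions. For $\X=\Sp$ we take the point,
and $\nu=1$.

Well-order the components $B_i$ of $B$, and choose base points. By
Theorem~\ref{thm:resolution} we can choose recursively rigid resolutions
$B\Gamma_i\to B_i$ of sizes $\mu_i\geq\nu$, with $\mu_i>|\Gamma_j|$ for all $j<i$. Let
$F_i$ and $P_i$ be their fibers and kernels, and let
$p:E=\coprod_iB\Gamma_i\to B$ be their sum.

We apply Lemma~\ref{lem:criterion} to $q^*p$ and the base points $e_i$ of the spaces
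$B\Gamma_i$. It is enough to check that each $\mathrm{tr}_{e_i,e_j}$ is an equivalence on
sections over each generator $T$. We may assume that $T$ is not initial.

For $i=j$, consider the maps
\[
\Gamma_i(T)\xrightarrow{\ \mathrm{tr}\ }\Aut_*\big((F_i)_T\big)
\xrightarrow{\ \rho\ }\Aut\big((P_i)_T\big).
\]
By Lemma~\ref{lem:discrete}, the middle term is discrete, $\rho$ is injective, and the
composite is conjugation. The composite is bijective by
Proposition~\ref{prop:sheafrigid}(1). Hence $\mathrm{tr}$ is an equivalence.

For $i\neq j$, the source of $\mathrm{tr}_{e_i,e_j}$ is initial, so it has no sections over
$T$. Neither has the target. Indeed, a pointed equivalence $(F_i)_T\simeq(F_j)_T$ would
give $(P_i)_T\cong(P_j)_T$ by Lemma~\ref{lem:discrete}(1), and this is excluded by
Proposition~\ref{prop:sheafrigid}(2).
\end{proof}

A family of spaces over a connected base $B$, with fiber $F$, is univalent exactly when
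its classifying map $B\to B\Aut(F)$ is an equivalence. So the case $\X=\Sp$ solves the
realization problem.

\begin{corollary}\label{cor:realize}
For every $\infty$-group $G$ there is an acyclic space $F$ with $\Aut(F)\simeq G$ as
$\infty$-groups. If $G$ is $n$-truncated, with $n\geq1$, then $F$ can be taken to be
$n$-truncated.
\end{corollary}

\begin{proof}
Let $F$ be the fiber of a rigid resolution of $BG$. For the second claim, the long
exact sequence gives $\pi_kF\cong\pi_kG$ for $k\geq2$.
\end{proof}

For $n=1$ this is a statement about ordinary groups. Given a group $Q$, a $Q$-module
$C$ and a class $k\in H^3(Q;C)$, there is an acyclic group $H$ with $\Out(H)\cong Q$ and
with center isomorphic to $C$ as a $Q$-module, such that the crossed module
$H\to\Aut(H)$ has $k$-invariant $k$.

The restriction to constant objects in Theorem~\ref{thm:main} cannot be removed.

\begin{proposition}\label{prop:sharp}
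Let $A$ be a connected space. An object of the $\infty$-topos $\Sp_{/A}$ is the base of
a univalent family if and only if it is constant.
\end{proposition}

\begin{proof}
One implication is Theorem~\ref{thm:main}. For the other, a family over an object
$B\to A$ is classified by a map $B\to\Sp^{\simeq}$. By \cite[Proposition 3.8]{GK}, it is
univalent in $\Sp_{/A}$ if and only if $B\to A\times\Sp^{\simeq}$ is a monomorphism.
Since $A$ is connected, $B$ is then equivalent over $A$ to $A\times V$, where $V$ is a
union of components of $\Sp^{\simeq}$.
\end{proof}

\topic{Beyond $\infty$-topoi.}
By \cite[Theorem 3.12]{GK}, a map between local objects for an accessible locally
cartesian localization of $\X$ is univalent in the localization if and only if it is
univalent in $\X$. We apply this in the two situations considered in
\cite[Section 6]{GK}.

\begin{corollary}
Let $n\geq1$, and let $B$ be an $n$-type. In every $(n+1)$-topos, the constant object
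on $B$ is the base of a univalent family.
\end{corollary}

\begin{proof}
Write the $(n+1)$-topos as $\tau_{\leq n}\X$ for an $\infty$-topos
$\X$.\footnote{[HTT 6.4.1.5]} The source and target of $q^*p$ are $n$-truncated, and
truncation is a locally cartesian localization by \cite[Lemma 1.8]{GK}.
\end{proof}

\begin{corollary}
Let $B$ be any space. In the $\infty$-category of motivic spaces over a field, the
constant object on $B$ is the base of a univalent family.
\end{corollary}

\begin{proof}
Let $\X$ be the $\infty$-topos of Nisnevich sheaves on smooth schemes over the field.
The $\mathbb A^1$-localization of $\X$ is locally cartesian
\cite[Proposition 6.7]{GK}, so it suffices to show that constant sheaves are
$\mathbb A^1$-invariant.

The components of a smooth scheme $S$ correspond to its generic points. Hence $\pi_0$
takes elementary Nisnevich squares to pushouts of sets along injections. So for any
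space $A$, the presheaf $S\mapsto A^{\pi_0S}$ is a Nisnevich sheaf~\cite{MV}. It is
obtained from the constant presheaf by forcing finite disjoint unions to go to
products, and so it is $q^*A$. It is visibly $\mathbb A^1$-invariant.
\end{proof}

\section{The homotopy type of the universe}\label{sec:universe}

\topic{The universes $\U_\kappa$.}
Fix an inaccessible cardinal $\kappa$. A space is $\kappa$-small if its set of
components and all its homotopy groups have cardinality less than $\kappa$. Let
$\U_\kappa\subset\Sp^{\simeq}$ be the union of the components $B\Aut(F)$ with $F$
$\kappa$-small. This is the homotopy type of the universe in Voevodsky's simplicial
model~\cite{KL}. Let $\U_\kappa^{\leq n}\subset\U_\kappa$ be the part where $F$ is an
$n$-type.

\begin{theorem}\label{thm:universe}
There is an equivalence
\[
\U_\kappa\ \simeq\ \coprod_{B}\ \coprod_{\kappa}B ,
\]
where $B$ runs through the equivalence classes of connected $\kappa$-small spaces. For
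$n\geq1$ the same formula holds for $\U_\kappa^{\leq n}$, with $B$ running through the
connected $\kappa$-small $(n+1)$-types.
\end{theorem}

\begin{proof}
Since $\kappa$ is inaccessible, $\U_\kappa$ has at most $\kappa$ components, and each of
them is $\kappa$-small. The components of $\U_\kappa^{\leq n}$ are moreover
$(n+1)$-types. So it remains to show that each $B$ occurs at least $\kappa$ times.

By Remark~\ref{rem:size}, $B$ has a rigid resolution of every sufficiently large size
$\mu<\kappa$. Its fiber $F_\mu$ is $\kappa$-small, and $B\Aut(F_\mu)\simeq B$ by
Theorem~\ref{thm:main}. If $B$ is an $(n+1)$-type, then $F_\mu$ is an $n$-type, as in
Corollary~\ref{cor:realize}. By Lemma~\ref{lem:discrete}(1), the quotient of
$\pi_1F_\mu$ by its center has cardinality $2^\mu$. The cardinals $2^\mu$ are unbounded in
the regular cardinal $\kappa$, so the spaces $F_\mu$ represent $\kappa$ different
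homotopy types.
\end{proof}

The hypothesis $n\geq1$ is necessary, since the components of $\U_\kappa^{\leq0}$ are
the classifying spaces of symmetric groups.

\begin{corollary}\label{cor:recognition}
Let $V$ be a space with at most $\kappa$ components, all of them $\kappa$-small. Then $V$
admits a monomorphism to $\U_\kappa$. If there is also a monomorphism $\U_\kappa\to V$,
then $V\simeq\U_\kappa$.
\end{corollary}

\begin{proof}
Each connected $\kappa$-small space occurs at most $\kappa$ times among the components of
$V$. In the second case it occurs exactly $\kappa$ times.
\end{proof}

\begin{example}
The following spaces are all equivalent to $\U_\kappa$:
\begin{enumerate}
\item $\U_\kappa\amalg\U_\kappa$ and $\U_\kappa\times\U_\kappa$;
\item the space of pointed $\kappa$-small spaces, which is the total space of the
universal family over $\U_\kappa$;
\item the space of $\kappa$-small $\infty$-categories.
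\end{enumerate}
For the product, the required monomorphism is $F\mapsto(F,\emptyset)$. For (2) it is
$F\mapsto F_+$, and for (3) it is the inclusion of $\infty$-groupoids. In particular, the
simplicial model of type theory validates the statements that a universe is equivalent
to its own square, and that every type in a universe merely embeds in that universe.
\end{example}

\topic{A universe containing itself.}
Girard's paradox rules out an ordinary type-theoretic universe that contains itself.
We finish by showing that univalence alone does not. Recall that $B\Aut(BG)\simeq
B\Out(G)$ when $G$ is a centerless group (cf.~\cite[6.5]{GK}).

\begin{theorem}\label{thm:self}
There is a non-contractible space $F$ with $B\Aut(F)\simeq F$. Thus there is a nontrivial
univalent family whose base is equivalent to its fiber.
\end{theorem}

\begin{proof}
Let $N_0=1$. For $n\geq1$, let $N_n=M_n\rtimes K_n$ be given by Theorem~\ref{thm:N}, with
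$\Lambda=N_{n-1}$ and with $\lambda=\lambda_n>|N_0\times\dots\times N_{n-1}|$. The
cardinals $\lambda_n$ increase. Put
\[
G=\prod_{n\geq1}N_n,\qquad G_n=\prod_{m>n}N_m\subset G .
\]
The group $G$ is nontrivial and centerless.

The groups $\prod_{m>n}M_m$ and $\prod_{m>n}K_m$ are products of symmetric groups of sets
of cardinality at least $\lambda_{n+1}$, and $G_n$ is their semidirect product. By
Lemma~\ref{lem:small}, every homomorphism $G_n\to G/G_n$ is trivial. So $G_n$ is
characteristic in $G$. Its centralizer $N_1\times\dots\times N_n$ is then characteristic
as well, and so is $N_n$, being the intersection of this centralizer with $G_{n-1}$.

Restriction therefore gives a homomorphism $\Aut(G)\to\prod_n\Aut(N_n)$, which is
clearly surjective. It is injective by~\ref{top:aut}, because the $N_n$ generate a normal
subgroup with trivial centralizer. Hence
\[
\Out(G)\cong\prod_{n\geq1}\Out(N_n)\cong\prod_{n\geq1}N_{n-1}\cong G ,
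\]
and $F=BG$ has the required property.
\end{proof}

\end{document}
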